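\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmM}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\mass}{{\mathbf m}}
\newcommand{\tang}{{\mathbf t}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}

\title[]{Intersection of curves with orbits of finite endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

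\begin{abstract}
We prove the dynamical Mordell--Lang conjecture for curves under every finite endomorphism of an algebraic variety in characteristic zero. The variety may have any dimension and need not be smooth or complete. In particular the result applies to all proper polynomial maps of $\C^N$.

The main tool is an inequality which limits how often a general curve can meet many disjoint preimages of a subset of codimension two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be an endomorphism of a variety $X$ over an algebraically closed field of characteristic zero. Given a point $x$ and a closed subvariety $V$, the dynamical Mordell--Lang conjecture of Ghioca and Tucker \cite{GT} predicts that $\{n\ge0,\ f^n(x)\in V\}$ is a finite union of arithmetic progressions, a single integer counting as a progression. For an irreducible curve $V$, this amounts to saying that $V$ is periodic as soon as it contains infinitely many points of the orbit.

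Xie's study of intersections of valuation rings in $k[x,y]$ \cite{X1} was aimed at this conjecture, and led to its proof for polynomial maps of the plane \cite{X2,X3}. Our first result concerns polynomial maps in any number of variables.

\begin{thm}\label{thmpoly}
Let $f:\C^N\to\C^N$ be a proper polynomial map. Any irreducible algebraic curve containing infinitely many points of an orbit of $f$ is periodic.
\end{thm}

Beyond the plane, the conjecture is known for \'etale maps by Bell, Ghioca and Tucker \cite{BGT}. Products of maps of curves are treated in \cite{BGKT,X2,XYZ} and in the recent preprint of Y.~Zhang \cite{Zh}. The closest work to Theorem \ref{thmpoly} is that of Yang and Zheng \cite{YZ1,YZ2,YZ3} on polynomial maps that extend to endomorphisms of $\P^N$. They obtain its conclusion for curves normalized by $\mathbb G_m$, and for all curves under a bound on the multiplicities of the periodic points at infinity.

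An arbitrary proper polynomial map need not extend to any compactification, and little is known about the growth of heights along its orbits. Our argument needs neither, and it works on any variety.

\begin{thmM}
Let $f$ be a finite endomorphism of a variety $X$ over an algebraically closed field of characteristic zero. Any irreducible closed curve in $X$ containing infinitely many points of an orbit of $f$ is periodic.
\end{thmM}

Theorem \ref{thmpoly} is the case $X=\A^N_\C$. If $X$ is projective and $f$ is any endomorphism, then $f$ is surjective, hence finite, on $f^n(X)$ for large $n$. We therefore also get the following.

\begin{cor}
In characteristic zero, the dynamical Mordell--Lang conjecture holds for all finite endomorphisms of surfaces, and for curves under all endomorphisms of projective varieties.
\end{cor}

We do not settle the conjecture for maps that are not finite, or for subvarieties of higher dimension. In particular the Main Theorem does not contain the case of non-proper plane maps proved in \cite{X2}.

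\bigskip

Two examples show where the difficulty lies. As in \cite{X2}, a curve $C$ meeting an orbit infinitely often gives a tower $\cdots\to C_2\to C_1\to C_0=C$ of preimages with the same property. All of them have genus at most one by Faltings' theorem. But a non-periodic curve may well carry such a tower. This happens for generic subtori under a monomial map. It also happens for $(x,y)\mapsto(g(x),g\circ g(y))$, where $g$ is any polynomial of degree at least two, with $C_n=\{x=g^n(y)\}$. In the first example there is no ramification, and in the second the curves become nearly parallel to an invariant fibration.

We show that for a minimal counterexample neither phenomenon occurs, and that ramification then forces the curves $C_n$ to have many tangencies with a fixed divisor. These tangencies are ruled out by a general inequality which we now state.

Call a variety $Y$ \emph{divisorial} if it is covered by affine open sets whose complements are supports of effective Cartier divisors. Quasi-projective varieties are divisorial. A \emph{parametrized curve} is a nonconstant rational map $\gamma$ from a smooth projective curve to $Y$, taken on its maximal domain of definition. We fix generators $z_1,\dots,z_M$ of the function field of $Y$ and set $\deg\gamma:=\sum_\alpha\deg(z_\alpha\circ\gamma)$.

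\begin{thm}\label{thmineq}
Let $Y$ be a divisorial variety over an algebraically closed field of characteristic zero, and let $T\subset Y$ be closed of codimension at least two. There is a constant $c$ with the following property.

For any $m\ge1$ and any dominant endomorphisms $\Phi_1,\dots,\Phi_m$ of $Y$, there is a proper closed subset $\cE\subset Y$ such that
$$\sum_{i=1}^m\frac{\#\gamma^{-1}(\Sigma_i)}{\deg(\Phi_i\circ\gamma)}\le c\,m^{3/4}$$
whenever the parametrized curve $\gamma$ is not contained in $\cE$, the sets $\Sigma_i\subset\Phi_i^{-1}(T)$ are pairwise disjoint, and $\Phi_i$ is quasi-finite at each point of $\Sigma_i$.
\end{thm}

The trivial bound is $cm$. The point of the theorem is that $c$ does not depend on the maps $\Phi_i$. As in \cite{X1}, the proof turns a numerical condition into an auxiliary function with prescribed vanishing. The Brunn--Minkowski inequality plays the part of the Hodge index theorem.

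Several ideas used below come from elsewhere. Counting sections to bound intersections in codimension two appears in \cite{Ba,Ma}. Reading a tangency as a condition of codimension two on the derivative is familiar from \cite{Ya,CZ}. Lemma \ref{lemcritical} is close in spirit to the length estimate of \cite{YZ3}. Section \ref{secprimes} uses the $p$-adic method of \cite{BGT,Po}, the $p$-adic attractor of \cite{X4}, and the choice of primes through Siegel's theorem of \cite{BGKT}; ramification of preimages in an attracting disc is used in one variable in \cite{Zh}. The use of recurrence for subvarieties goes back to Favre and Gignac, see \cite{Gi,X3}.

\bigskip

Theorem \ref{thmineq} is proved in Section \ref{secineq}. In Section \ref{secfactors} we construct models for invariant subfields and choose a minimal counterexample. Section \ref{secprimes} gives its arithmetic properties, and Section \ref{sectower} studies the geometry of the curves $C_n$. The Main Theorem is proved in Section \ref{secproof}.

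All fields have characteristic zero, except for residue fields in Section \ref{secprimes}. Varieties are separated and geometrically integral. The letter $c$ denotes positive constants that may change from line to line.

\section{Curves through subsets of codimension two}\label{secineq}

In this section the ground field $k$ is algebraically closed.

\subsection{Degrees}
A statement holds for \emph{general} $\gamma$ if it holds for all parametrized curves not contained in some proper closed subset. We use two elementary facts.
\begin{itemize}
\item[(D1)] If a rational function $h$ is algebraic over $k(u_1,\dots,u_r)$, then $\deg(h\circ\gamma)\le c\sum\deg(u_i\circ\gamma)$ for general $\gamma$.
\item[(D2)] If $H$ is a big Cartier divisor on a complete birational model of $Y$, then $c^{-1}\deg\gamma\le\deg\gamma^*H\le c\deg\gamma$ for general $\gamma$.
\end{itemize}
For (D1), bound the poles of $h$ using its minimal polynomial. For (D2), note that if $H$ is big and $H'$ is any divisor on a smooth projective model, then $cH-H'$ has a section for some $c$.

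Being divisorial is preserved by products and by extension of the ground field. It also passes to varieties that are affine over a divisorial one, such as closed subvarieties and normalizations.

\subsection{Auxiliary sections}

\begin{pro}\label{prosection}
Let $V$ be a normal complete variety of dimension $n\ge2$. Let $m>n^{16}$ and $\lambda:=\lfloor m^{1/4}\rfloor$. For $1\le i\le m$, let $H_i$ be a big Cartier divisor, $a_i,b_i$ two nonzero sections of $H_i$, and $w_i$ a positive rational number. Set $L:=\sum w_iH_i$.

Then there are a set $I$ containing all but at most $m^{3/4}$ of the indices, an integer $l\ge1$, and a nonzero section $s$ of $lL$ such that, for $i\in I$,
$$s\in(a_i^{l\lambda w_i},b_i^{l\lambda w_i})$$
at each point lying on no common component of $\dv a_i$ and $\dv b_i$.
\end{pro}

\begin{proof}
For a Weil $\Q$-divisor $D$ put $\vol(D):=\lim n!\,h^0(lD)/l^n$, over sufficiently divisible $l$. The limit exists, and $\vol^{1/n}$ is superadditive on divisors of positive volume. This is the Brunn--Minkowski inequality for Okounkov bodies of graded linear series \cite[\S2.3]{LM}. On big Cartier divisors the volume is of class $C^1$ by \cite[Theorem A]{BFJ}, applied on a projective resolution. By Euler's identity the nonnegative numbers
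$$p_i:=\frac{w_i}{n\vol(L)}\,\frac{d}{dt}\Big|_{t=0}\vol(L+tH_i)$$
have sum $1$. We take $I:=\{i,\ p_i\le m^{-3/4}\}$.

Fix $i\in I$. Let $A$ and $B$ be the Weil divisors obtained from $\dv a_i$ and $\dv b_i$ by removing their common part. They are linearly equivalent and have no common component. Hence for any Weil divisor $D$ and any integer $t\ge0$, the subspace
\begin{equation}\label{eqkoszul}
H^0(D-tA)+H^0(D-tB)\subset H^0(D)
\end{equation}
has codimension $h^0(D)-2h^0(D-tA)+h^0(D-2tA)$. As this is nonnegative, $\phi(t):=\vol(L-tA)/\vol(L)$ is convex on $\Q$. Moreover $\phi(-t)\le\vol(L+tH_i)/\vol(L)$ for $t>0$. It follows that
$$1-\phi(\lambda w_i)\le n\lambda p_i\le 1/2.$$
Write $\phi(\lambda w_i)=(1-\eta)^n$, so that $0\le\eta\le n\lambda p_i$. Superadditivity gives $\phi(2\lambda w_i)\le(1-2\eta)^n$. Therefore
$$\phi(0)-2\phi(\lambda w_i)+\phi(2\lambda w_i)\le n^2\eta^2\le n^4\lambda^2p_i^2.$$
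The sum of the right hand sides over $I$ is at most $n^4m^{-1/4}<1$. So for $l$ large and divisible, the subspaces \eqref{eqkoszul} with $D=lL$, $t=l\lambda w_i$ and $i\in I$ have a nonzero common element.
\end{proof}

\subsection{Proof of Theorem \ref{thmineq}}
We may assume that $Y$ is normal of dimension $n\ge2$. Cover it by finitely many affine open sets $U$ as in the definition of a divisorial variety. It suffices to treat the case where all $\Phi_i(\Sigma_i)$ lie in one of them. Choose nonzero $a,b\in\cO(U)$ vanishing on $T\cap U$, whose common zero set has codimension at least two.

By Nagata's theorem and blowing up, $Y$ has a normal compactification $\bar Y$ in which $\bar Y\setminus U$ is the support of an effective Cartier divisor $H$. Each element of $\cO(U)$ is a section of a multiple of $H$. So $H$ is big, and we may assume that $a,b$ are sections of $H$. Let $V\supset Y$ be the normalization of the closure of the graph of $(\Phi_1,\dots,\Phi_m)$ in $\bar Y^{m+1}$. Let $H_i,a_i,b_i$ be the pull-backs of $H,a,b$ by $\Phi_i:V\to\bar Y$. By quasi-finiteness, no common component of $\dv a_i$ and $\dv b_i$ meets $\Sigma_i$.

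Put $d_i:=\deg\gamma^*H_i$ and $N_i:=\#\gamma^{-1}(\Sigma_i)$. For general $\gamma$ we have $N_i\le d_i$, and $0<d_i\le c\deg(\Phi_i\circ\gamma)$ with $c$ depending only on $H$ and the generators $z_\alpha$. It thus suffices to show that $\sum N_i/d_i\le5m^{3/4}$ when $m>n^{16}$.

Let $w_i$ be the power of $2$ such that $d_1\le w_id_i<2d_1$. By (D2), only finitely many tuples $(w_i)$ occur for general $\gamma$. Apply Proposition \ref{prosection} to each of them, and include the zeros of the resulting sections in $\cE$. Counting the zeros of $s\circ\gamma$ gives
$$\sum_{i\in I}\lambda w_iN_i\le\sum_{i=1}^m w_id_i\le2md_1.$$
Hence $\sum_{i\in I}N_i/d_i\le2m/\lambda\le4m^{3/4}$. The other indices contribute at most $m^{3/4}$. \qed

\subsection{Critical fixed subvarieties}
The preimages of a periodic subvariety are not disjoint, so Theorem \ref{thmineq} says nothing about them. We shall use the next lemma instead.

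\begin{lem}\label{lemcritical}
Let $g$ be a finite endomorphism of a normal variety $X$ of dimension $N$. Let $W$ be an irreducible closed subset such that $g(W)=W$ and $g$ is not \'etale at the generic point of $W$. There is a constant $c$ such that for each large $i$, some dense open subset $W^\circ\subset W$ satisfies
$$\#\gamma^{-1}(W^\circ)\le c\,2^{-i/N}\sum_{j=0}^i\deg(g^j\circ\gamma)\quad\text{for general }\gamma.$$
\end{lem}

\begin{proof}
All constants in this proof are independent of $i$. Put $r:=\dim W$. Let $U\subset\A^M$ be an affine open subset of $X$ meeting $W$, with coordinates $z$. Let $V_l$ be the space of functions that are polynomials of degree at most $l$ in each of $z,z\circ g,\dots,z\circ g^i$. These tuples define a rational map to $(\P^M)^{i+1}$. Denote by $\delta_X$ and $\delta_W$ the degrees of the images of $X$ and $W$ in the Segre embedding. Then
$$\dim V_l\sim\delta_X\,l^N/N!\quad\text{and}\quad\dim V_l|_W\sim\delta_W\,l^r/r!.$$

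Choose a system of parameters $h_1,\dots,h_{N-r}\in\cO(U)$ of $\cO_{X,W}$. As $X$ is normal, the local degree of $g$ at a general point of $W$ is at least $2$. So the parameters $h_\alpha\circ g^i\in V_c$ have multiplicity at least $2^i$. The refined B\'ezout theorem \cite[\S12.3]{Fu} gives
\begin{equation}\label{eqbezout}
2^i\delta_W\le c\,\delta_X.
\end{equation}

Choose a smooth affine variety mapping birationally to $U$ and containing a prime divisor $E$ that dominates $W$. Let $\partial$ be a regular vector field on it, generically transverse to $E$. Let $A_l$ be the space of polynomials of degree at most $l$ in its coordinates. The ring of $U\cap g^{-1}(U)$ is generated by $z$ and $z\circ g$, so $d(z\circ g)=\Psi(z,z\circ g)\,dz$ for a polynomial matrix $\Psi$. By the chain rule $\partial(z\circ g^j)$ has entries in $V_cA_c$ for $j\le i$. Hence
$$\partial^\beta V_l\subset V_{l+c\beta}A_{c\beta}\quad\text{for all }\beta\ge0.$$
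By Noether normalization for $E\to W$, the space $A_l|_E$ lies in a sum of at most $c\,l^{N-r-1}$ spaces of the form $h\cdot V_{cl}|_W$ with $h\in k(E)$.

Now $\ord_Es\ge t$ if and only if $\partial^\beta s|_E=0$ for all $\beta<t$. For $l$ large and $t\ge l$, this imposes at most $c\,\delta_Wt^N$ linear conditions on $s\in V_l$. By \eqref{eqbezout}, for large $i$ and then large $l$, there is a nonzero $s\in V_l$ with $\ord_Es\ge c^{-1}2^{i/N}l$. Izumi's theorem \cite{Re} says that $\ord_E\le c\ord_{\fm}$ on $\cO_{X,W}$, where $\fm$ is the maximal ideal. So $s$ vanishes to order at least $c^{-1}2^{i/N}l$ on a dense open subset of $W$. We conclude since $\deg(s\circ\gamma)\le c\,l\sum_j\deg(g^j\circ\gamma)$.
\end{proof}

\section{Factors of finite endomorphisms}\label{secfactors}

In this section $K$ is a finitely generated field. A \emph{system} is a normal variety $X$ over $K$ with a finite endomorphism $f$. The map $f$ is then surjective and universally open. We shall use that the class group of a normal variety over $K$ is finitely generated, by the theorems of Mordell--Weil and N\'eron \cite{La}.

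\subsection{Totally invariant open sets}
If a subset $D$ satisfies $f^{-1}(D)\subset D$, then its closure is \emph{totally invariant}, that is $f^{-1}(\bar D)=\bar D$. Indeed $f^{-1}(\bar D)\subset\bar D$ since $f$ is open, the sequence $f^{-n}(\bar D)$ is stationary, and $f$ is surjective. A nonempty totally invariant open set is again a system.

\begin{lem}\label{lemfactorial}
Any system has a nonempty totally invariant open subset which is $\Q$-factorial, and hence divisorial.
\end{lem}

\begin{proof}
Since $\Cl(X)$ is finitely generated, the $\Q$-factorial locus is open. If $f^*D$ is $\Q$-Cartier at $x$, then taking a norm between the completed local rings shows that $D$ is $\Q$-Cartier at $f(x)$. So the complement of this locus contains its own preimage, and is totally invariant. Finally the complement of an affine open set has pure codimension one.
\end{proof}

\subsection{Models of factors}
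A \emph{factor} of a system is a subfield $F\supset K$ of $K(X)$ which is algebraically closed in $K(X)$ and satisfies $f^*F\subset F$. Its dimension is its transcendence degree. Note that $F$ is finite over $f^*F$. The characteristic polynomial over $f^*K(X)$ of an element of $F$ has coefficients that are algebraic over $f^*F$, so they lie in $f^*F$.

A prime divisor is \emph{vertical} for $F$ if its valuation is nontrivial on $F$, and \emph{horizontal} otherwise. A prime divisor $P$ is vertical if and only if $f(P)$ is.

\begin{pro}\label{profactor}
Let $F$ be a factor of $(X,f)$. There is a system $(B,f_B)$ with function field $F$ such that the map $\rho:X\dashrightarrow B$ is regular on a nonempty totally invariant open set, and $\rho\circ f=f_B\circ\rho$.
\end{pro}

\begin{proof}
We may assume that $X$ is $\Q$-factorial. Put $r:=\dim X-\dim F$.

\smallskip
\noindent{\bf Step 1}. Let $G$ be the group of vertical divisors modulo divisors of elements of $F^*$. A dense open subset of $X$ maps smoothly, with geometrically irreducible fibers, onto a smooth model $B_1$ of $F$. So $G$ is an extension of $\Cl(B_1)$ by a finitely generated group. Both $f^*$ and $f_*$ act on $G$, and $f_*f^*=\deg f$. Hence $f^*$ is bijective on $G\otimes\Q$.

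\smallskip
\noindent{\bf Step 2}. Call $x\in X$ \emph{good} if some tuple $u=(u_j)$ of elements of $F\cap\cO_{X,x}$ defines a map whose fiber has dimension $r$ at $x$. Good points form a dense open set. If $y=f(x)$ is good, then so is $x$, by pulling back.

Conversely let $x$ be good, with $u_0=1$. Let $A$ be the sum of the polar divisors of the $u_j$. By Step 1 we can write $nA=f^*A'+\dv s$ with $n\ge1$, $A'$ Cartier and $s\in F^*$. Let $f^*c_{jl}$, with $c_{jl}\in F$ and $l\ge1$, be the coefficient of weight $l$ in the characteristic polynomial of $su_j$. If $\alpha$ is a local equation of $A'$ at $y$, the functions $(f^*\alpha)su_j$ are regular along $f^{-1}(y)$. So $\alpha^lc_{jl}\in\cO_{X,y}$. As $(f^*\alpha)s$ is a unit at $x$, some $\alpha^lc_{0l}$ is a unit at $y$. For this $l$, the functions
$$v_{jl'}:=c_{jl'}^{\,l}/c_{0l}^{\,l'}$$
belong to $F\cap\cO_{X,y}$. Their values determine the characteristic polynomials up to a common rescaling of the roots and finitely many choices. So near $x$, the map $u$ takes finitely many values on each fiber of $v\circ f$. Since $f$ is finite and open, the fiber of $v$ has dimension $r$ at $y$.

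Thus the good locus is totally invariant, and we may assume that it is $X$.

\smallskip
\noindent{\bf Step 3}. For $x$ and $u$ as above, let $B_u$ be the normalization of $\Spec K[u]$ in $F$. The map $X\dashrightarrow B_u$ is regular and equidimensional near $x$, hence open there by Chevalley's criterion. It follows that $\Lambda_x:=F\cap\cO_{X,x}$ is a local ring of $B_u$. Gluing open subsets of finitely many $B_u$, we get a normal integral scheme $B$ of finite type whose points are the distinct rings $\Lambda_x$, and a morphism $\rho:X\to B$. Since $\Lambda_{f(x)}=(f^*)^{-1}\Lambda_x$, the map $f$ descends to an endomorphism $f_B$.

We check that $f_B$ is finite. Given $y\in X$, let $\Lambda$ be the integral closure of $f^*\Lambda_y$ in $F$. For $x\in f^{-1}(y)$ the ring $\Lambda_x$ is a localization of $\Lambda$ at a maximal ideal, as one sees by pulling back a tuple $u$ from $y$. Taking characteristic polynomials shows that $\Lambda=\bigcap_{x\in f^{-1}(y)}\Lambda_x$. So every maximal ideal of the semilocal ring $\Lambda$ occurs. Hence $f_B$ identifies $B$ with the normalization of $B$ in the extension $f^*:F\to F$.

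\smallskip
\noindent{\bf Step 4}. It remains to make $B$ separated. Let $D\subset B$ be the set of centers of those valuations of $F$ that have at least two centers. It is not dense. Suppose that $f_B(b)$ and $b'\ne f_B(b)$ are centers of one valuation. By normality this valuation has an extension centered at $b$, and by finiteness the extension also has a center above $b'$. So $f_B^{-1}(D)\subset D$, and we may remove $\bar D$ from $B$.
\end{proof}

\subsection{A minimal counterexample}\label{subsecminimal}
Call a system \emph{bad} if it has dimension at least two, and some $K$-point has a Zariski dense orbit meeting some curve infinitely often. Here $K$ is allowed to vary. Badness is preserved by each of the following operations:
\begin{itemize}
\item extending $K$ finitely, or replacing $f$ by an iterate;
\item restricting to a nonempty totally invariant open set;
\item passing to a model of a factor of dimension at least two;
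\item passing to a finite normal cover to which $f$ lifts, after extending $K$.
\end{itemize}

\begin{lem}
If the Main Theorem is false, then there is a bad system.
\end{lem}

\begin{proof}
Suppose that the orbit of $x$ has infinitely many points on a non-periodic curve $C$. Among the suborbits $\{f^{a+qn}(x),\ n\ge0\}$ with this property, choose one whose closure $X_1$ is minimal. Then $f^q$ permutes the components of $X_1$, so $X_1$ is irreducible by minimality. It contains $C$ strictly. Its normalization, with the lift of $f^q$, is a bad system over a finitely generated field.
\end{proof}

From now on we assume that a bad system exists, and seek a contradiction. We choose one of minimal dimension $N$. Subject to this, we maximize the transcendence degree $\nu$ of the field generated by its one-dimensional factors. Then no bad system of dimension $N$ has a factor of dimension between $2$ and $N-1$. By the results above we may assume that $X$ is divisorial and that one of the following holds.
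\begin{itemize}
\item $\nu=0$.
\item $\nu=1$, and the unique one-dimensional factor is given by a morphism $\rho$ from $X$ to a smooth projective curve.
\item $\nu=2$, the variety $X$ is a product of two smooth projective curves with projections $\rho_1,\rho_2$, and $f=\phi_1\times\phi_2$.
\end{itemize}
We write $x_l$ for the points of the dense orbit, and $C$ for an irreducible curve containing infinitely many of them. It is not preperiodic. Replacing it by a forward image, we assume that it meets the smooth locus of $X$.

Subvarieties are now taken over the countable field $k:=\bar K$, and $K$ is extended finitely when needed. A prime divisor is \emph{ramified} if $f$ is ramified along it, and \emph{wandering} if it is not preperiodic.

\section{Reduction modulo primes}\label{secprimes}

\subsection{The tower of curves}
We use two finiteness theorems over finitely generated fields. A curve with infinitely many $K$-points has geometric genus at most one (Faltings \cite{FW}). A smooth affine curve with infinitely many integral points over a finitely generated ring has at most two points at infinity (Siegel--Lang \cite[Chapter 8]{La}; see also \cite[\S3.1]{X3}).

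Fix a non-principal ultrafilter $\mathcal U$ containing $\{l,\ x_l\in C\}$. Let $C_n$ be the component of $f^{-n}(C)$ that contains $x_{l-n}$ for a set of $l$ belonging to $\mathcal U$. It is defined over $K$, and $f(C_{n+1})=C_n$. Let $\iota_n:\tilde C_n\dashrightarrow X$ be its parametrization by its smooth projective model. Let
$$g_{n,j}:\tilde C_n\to\tilde C_{n-j}$$
be the map induced by $f^j$, and let $e_{n,j}\le(\deg f)^j$ be its degree. As $f$ is finite, $\iota_n$ is defined at $t$ if and only if $\iota_{n-j}$ is defined at $g_{n,j}(t)$.

Choose a finitely generated ring $A$, smooth over $\Z[1/2]$ and with fraction field $K$, over which the data spread out. We get a separated model $\mathcal X$ with a finite endomorphism $f$, points $x_l\in\mathcal X(A)$, and a smooth model $\mathcal C$ of the normalization of $C$, finite over $\mathcal X$. The finiteness theorems show that $\tilde C_n$ has genus at most one, and that $\iota_n$ is undefined at no more than two points. By Riemann--Hurwitz,
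\begin{equation}\label{eqRH}
\text{the ramification divisor of $g_{n,j}$ has degree at most $2(\deg f)^j$.}
\end{equation}

\subsection{The $p$-adic attractor}
Modulo a maximal ideal $\mathfrak p$ of $A$ the orbit is preperiodic. We call its periodic part \emph{the cycle at $\mathfrak p$}.

\begin{lem}\label{lempadic}
\begin{itemize}
\item[(i)] For every choice of model and every $\mathfrak p$, the cycle at $\mathfrak p$ contains a point where $f$ is not \'etale.
\item[(ii)] The set $\{n,\ e_{n,1}\ge2\}$ has positive lower density.
\end{itemize}
\end{lem}

\begin{proof}
Let $\fo$ be the ring of Witt vectors of $A/\mathfrak p$, with valuation $v$ such that $v(p)=1$. Lifting \'etale coordinates to algebraically independent elements gives an embedding $A\to\fo$ compatible with reduction. We work over $\fo$.

For a set of $l$ belonging to $\mathcal U$, the point $x_l$ lifts to a point of $\mathcal C(\fo)$ with a fixed reduction $\bar y$. The image $\bar x$ of $\bar y$ in $\mathcal X$ is fixed by some $f^q$. Let $(\cO,\fm)$ be the completed local ring at $\bar x$, and set $\sigma:=(f^q)^*$. The rings $\cO/\fm^s$ are finite, so $\sigma^{n!}$ converges to an idempotent endomorphism $\pi$. Put $I:=\ker\pi$. Then $\fm=\pi(\fm)+I$, and $\sigma$ is an automorphism of $\pi(\cO)\cong\cO/I$.

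We claim that no point $x_l$ reducing to $\bar x$ is a zero of $I$. Suppose otherwise. Write $\cO/I$ as a quotient of $\fo[[T_1,\dots,T_d]]$ with $d$ minimal. Then $\sigma$ lifts to a tuple $\Psi$ of power series with $\Psi(0)\equiv0$ modulo $p$ and invertible linear part. Some iterate of $p^{-1}\Psi(pT)$ is congruent to the identity modulo $p$. By Poonen's theorem \cite{Po}, for $p\ge3$ the orbits of such a map are analytic functions of $n\in\Z_p$. An analytic function on $\Z_p$ with infinitely many zeros vanishes identically. Applying this to the equations of $C$, we see that $C$ contains $x_l$ for all $l$ in an infinite arithmetic progression. This contradicts the density of the orbit.

In particular $I\ne0$, so $\sigma$ is not an automorphism. This proves (i).

By the Artin--Rees lemma, after replacing $q$ by a multiple we have $\sigma(I)\subset\fm I$. For a point $y$ reducing to $\bar x$, defined over a finite extension of $\fo$, let $\tau(y)$ and $\varsigma(y)$ be the minima of $v(h(y))$ for $h\in I$ and for $h\in\pi(\fm)$. Both are positive, and
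\begin{equation}\label{eqdouble}
\varsigma(f^q(y))=\varsigma(y),\qquad\tau(f^q(y))\ge\tau(y)+\min\{\tau(y),\varsigma(y)\}.
\end{equation}
Fix a point $y$ of the orbit with a lift $\tilde y\in\mathcal C(\fo)$ reducing to $\bar y$. By the claim, $\tau(y)<\infty$.

Let $n=jq$. The normalization $\mathcal C_n$ of $\mathcal C$ in the function field of $C_n$ maps to $\mathcal X$, since $f$ is finite. Reducing a suitable point $x_{l-n}$ gives a closed point of $\mathcal C_n$ lying above both $\bar y$ and $\bar x$. By going-down, it is the reduction of a preimage of $\tilde y$. We get a point $y_j$ of degree at most $e_{n,n}$, reducing to $\bar x$, with $f^{jq}(y_j)=y$.

By \eqref{eqdouble}, $\tau$ is at least doubled at each of the $j$ steps from $y_j$ to $y$, with at most $\tau(y)/\varsigma(y)$ exceptions. Hence $1/e_{n,n}\le\tau(y_j)\le c\,2^{-j}$. Since $e_{n,n}$ is the product of the bounded numbers $e_{i,1}$ for $i\le n$, this proves (ii).
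\end{proof}

\subsection{Wandering ramification}

\begin{pro}\label{prowandering}
\begin{itemize}
\item[(i)] There is a wandering ramified divisor.
\item[(ii)] If a factor is given by a morphism $\rho$ from $X$ to a smooth projective curve, then some wandering ramified divisor is horizontal for it.
\end{itemize}
\end{pro}

\begin{proof}
Let $D$ be the union of the forward orbits of the preperiodic ramified divisors. It is a proper closed invariant set, so it does not contain $C$. Thus $S:=C\cap(D\cup\operatorname{Sing}X)$ is finite. By purity of the branch locus, $f$ is \'etale at each point that lies on no ramified divisor and has a smooth image. We choose the model so that these facts persist in all fibers.

Suppose that the cycle at $\mathfrak p$ contains a point of the reduction of $C$ outside that of $S$, and avoids the wandering ramified divisors. Then it avoids $D$, which is invariant. Going backwards along the cycle from this smooth point, we find that $f$ is \'etale along the whole cycle. This contradicts Lemma \ref{lempadic}. So it suffices to produce such a $\mathfrak p$ when (i) or (ii) fails.

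Suppose that (i) fails. Choose three points of the orbit which are smooth points of $C$ outside $S$. Localize $A$ so that they avoid $S$ in every fiber. By the theorem of Siegel--Lang, some other point of the orbit on $C$ is congruent to one of them modulo some $\mathfrak p$. Its reduction then belongs to the cycle, as required.

Suppose that (ii) fails, and let $\phi$ be the induced map of the base curve. If $\phi$ is \'etale, then all iterated preimages of a vertical ramified divisor are multiple components of fibers of $\rho$. There are finitely many such components, so this divisor is not wandering. This contradicts (i).

So $\phi$ is a map of $\P^1$ of degree at least two. Choose a periodic cycle of $\phi$ with at least three points, disjoint from $\rho(S)$ and from the images of the wandering ramified divisors. Enlarge $A$ so that $\rho$, $\phi$ and this disjointness extend to the model. By Siegel--Lang, some $\rho(x_l)$ falls into this cycle modulo some $\mathfrak p$. The cycle at $\mathfrak p$ lies above it and meets the reduction of $C$, as required.
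\end{proof}

\section{Asymptotic geometry of the tower}\label{sectower}

\subsection{Limits along ultrafilters}
Let $\Omega$ be the compact space of non-principal ultrafilters on $\mathbb N$. A property holds \emph{for $\omega$-most $n$} if it holds on a set belonging to $\omega$. The translation $n\mapsto n-1$ induces a homeomorphism $\omega\mapsto\omega-1$ of $\Omega$.

A weak limit of the uniform measures on $\{1,\dots,n\}$ is an invariant probability measure on $\Omega$. By Lemma \ref{lempadic} and Poincar\'e recurrence, the invariant set where
\begin{equation}\label{equnbounded}
\lim_{j\to\infty}\lim_\omega e_{n,j}=\infty
\end{equation}
has positive measure. We restrict the measure to this set, and ``almost every'' refers to the restriction.

The subvarieties attached to $\omega$ below are defined by countably many conditions of the form $S\in\omega$, and depend measurably on $\omega$. They range over countable sets, since $k$ is countable. By Poincar\'e recurrence, for almost every $\omega$ such a subvariety takes the same value at $\omega$ and at $\omega-j$ for infinitely many $j\ge1$.

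\begin{lem}\label{lemgeneric}
For almost every $\omega$, no proper closed subset of $X$ contains $C_n$ for $\omega$-most $n$.
\end{lem}

\begin{proof}
Let $X_\omega$ be the smallest closed set containing $C_n$ for $\omega$-most $n$. It is irreducible and $f(X_\omega)=X_{\omega-1}$. So it is periodic for almost every $\omega$. It contains a point of the dense orbit, hence equals $X$.
\end{proof}

Thus any statement about general curves applies to $\iota_n$ for $\omega$-most $n$. We measure degrees using the coordinates $z$ of an affine open subset of $X$, and set $D_n:=\deg\iota_n$. Note that $\deg(f^j\circ\iota_n)=e_{n,j}D_{n-j}$.

\subsection{Fibers of the tower}
A \emph{pair curve of depth $M$} at level $n$ is the normalization of a component of $\tilde C_n\times_{\tilde C_{n-M}}\tilde C_n$, with its natural rational map to $X\times X$.

\begin{pro}\label{propairs}
For almost every $\omega$ we have $\lim_\omega D_n=\infty$. Moreover there is an irreducible closed subset $Y_\omega\subset X\times X$ containing the diagonal, with $(f\times f)(Y_\omega)=Y_{\omega-1}$, such that:
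\begin{itemize}
\item[(i)] for any proper closed $\cE\subset Y_\omega$ there is an $M$ such that, for $\omega$-most $n$, some pair curve of depth $M$ at level $n$ lies in $Y_\omega$ but not in $\cE$;
\item[(ii)] either $Y_\omega=X\times X$, or $Y_\omega$ is a hypersurface and $\nu\ge1$;
\item[(iii)] if $Y_\omega$ is a hypersurface and $\nu=1$, then $\rho(y)=\rho(y')$ for all $(y,y')\in Y_\omega$.
\end{itemize}
\end{pro}

\begin{proof}
\noindent{\bf Step 1}. Embed the fields $k(C_n)$ compatibly in an algebraic closure $\mathbb K$ of $k(C)$, and let $\mathbb K^\omega$ be its ultrapower. The generic points of the $C_n$ define a point $\eta\in X(\mathbb K^\omega)$, and $k(\eta)\cong k(X)$ by Lemma \ref{lemgeneric}. Let $G$ be the group of automorphisms of $\mathbb K^\omega$ given by sequences $\tau_n\in\operatorname{Gal}(\mathbb K/k(C_{n-M}))$, for some $M$ independent of $n$. The orbit $G\eta$ is infinite by \eqref{equnbounded}. Its points are algebraic over $k(\eta)$, since they lie in the finite sets $f^{-M}(f^M(\eta))$.

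The group $G$ permutes transitively the components of the closure of $G\eta$ in $X_{\mathbb K^\omega}$, and each point of $G\eta$ lies on exactly one of them. Let $\Delta$ be the component through $\eta$, let $r\ge1$ be its dimension, and let $F\supset k$ be its field of definition. Then $F$ is algebraic over $k(\eta)$. The stabilizer of $\Delta$ fixes $F$ and acts transitively on the dense subset $G\eta\cap\Delta$. So $\eta$ is a generic point of $\Delta$ over $F$. Consequently $F$ is algebraically closed in $F(\eta)$ and has transcendence degree $N-r$.

Let $Y_\omega$ be the closure over $k$ of $\{\eta\}\times\Delta$. It has dimension $N+r$. It is the component containing the diagonal of the closure over $k$ of $\{\eta\}\times G\eta$. The pairs $(\eta,\eta')$ with $\eta'\in G\eta\cap\Delta$ are dense in it, and each is represented by generic points of pair curves of a fixed depth. This gives (i). The objects attached to $\omega-1$ are $f(\eta)$ and $f(\Delta)$, which gives the equivariance.

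\smallskip
\noindent{\bf Step 2}. For almost every $\omega$ we have $Y_{\omega-q}=Y_\omega$ for some $q\ge1$. The geometric components of the generic fiber of the first projection of $Y_\omega$ are the conjugates of $\Delta$ over $k(\eta)$. So $Y_\omega$ determines the extension $F(\eta)$ of $k(X)$, with its subfield $F$, up to isomorphism. As $f^q(\Delta)$ is defined over $F$, it follows that $(f^q)^*$ extends to an endomorphism of $F(\eta)$ preserving $F$.

Hence $f^q$ lifts to the normalization $X'$ of $X$ in $F(\eta)$. Over a finite extension of $K$ this is a bad system of dimension $N$, and $F$ is a factor of it. By the minimality of $N$ we have $N-r\le1$. If $N-r=1$, the maximality of $\nu$ gives $\nu\ge1$. If moreover $\nu=1$, it also shows that $F$ contains the factor defined by $\rho$, so that $\rho$ is constant on $\Delta$. This proves (ii) and (iii).

\smallskip
\noindent{\bf Step 3}. Suppose that $\lim_\omega D_n<\infty$. Then $G\eta$ lies on a curve defined over the ultrapower $k^\omega$. So $r=1$, $N=2$ and $F\subset k^\omega$. Let $\rho'$ be the map to a curve defined by $F$ on a totally invariant open set $X'_0\subset X'$. Call \emph{leaves} the closures of the images in $X$ of the components of its fibers. The number of leaves through a point outside the image of $X'\setminus X_0'$ is bounded, and $f^q$ maps leaves to leaves. Since $F\subset k^\omega$, some $C_n$ is a leaf.

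Choose integers $l_1<l_2<\cdots$, congruent modulo $q$, with $x_{l_i}\in C$. For $l\ge l_s$ congruent to $l_1-n$ modulo $q$, the point $x_l$ lies on the $s$ distinct leaves $f^{l-l_i}(C)$, $i\le s$. These points $x_l$ are Zariski dense and $s$ is arbitrary, a contradiction.
\end{proof}

\subsection{Masses}
For a locally closed subset $W$ of $X$ which is not dense, define
$$\mass_\omega(W):=\lim_\omega\ \#\iota_n^{-1}(W)/D_n.$$
This is finite for almost every $\omega$, by (D1) applied to local equations of hypersurfaces containing $W$. Since $D_n$ tends to infinity, \eqref{eqRH} allows us to neglect the ramification of $g_{n,j}$ for fixed $j$. In particular
\begin{equation}\label{eqpull}
\#\iota_n^{-1}(f^{-j}(W))=e_{n,j}\,\#\iota_{n-j}^{-1}(W)+O_j(1).
\end{equation}

\begin{pro}\label{prothin}
Let $W$ be an irreducible closed subset of codimension at least two, such that $f^i(W)$ lies in a ramified divisor for some $i\ge0$. Then $\mass_\omega(W)=0$ for almost every $\omega$.
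\end{pro}

\begin{proof}
We use induction on $\dim W$. We may thus assume that $\mass_\omega(W^\circ)=\mass_\omega(W)$ for almost every $\omega$ and all dense open subsets $W^\circ\subset W$.

Suppose first that $W$ is not periodic, and that $\mass_\omega(W)\ge\varepsilon>0$ on a set of positive measure. By recurrence, for any $m$ there are $\omega$ and $j_1<\dots<j_m$ such that all $\omega-j_a$ lie in this set. Removing from $W$ the sets $f^{-j}(W)$ for $1\le j\le j_m$ leaves a dense open subset $W^\circ$. The sets $\Sigma_a:=f^{-j_a}(W^\circ)$ are pairwise disjoint. Theorem \ref{thmineq} and \eqref{eqpull} give $m\varepsilon\le c\,m^{3/4}$, which is absurd for large $m$.

Suppose now that $W$ has period $q$, and let $\hat W$ be the union of its images. The components of $f^{-1}(\hat W)$ outside $\hat W$ are not periodic, so they have mass zero by the first case. By \eqref{eqpull} we get
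$$\mass_\omega(\hat W)=a(\omega)\,\mass_{\omega-1}(\hat W),\quad\text{where }a(\omega):=\lim_\omega\deg(f\circ\iota_n)/D_n.$$
The function $\log a$ is essentially bounded by (D1). On the invariant set where $\mass_\omega(\hat W)>0$, its Birkhoff sums are $\log\mass_\omega(\hat W)-\log\mass_{\omega-j}(\hat W)$. By recurrence they are bounded along a subsequence, so by Birkhoff's theorem they are $o(j)$. In other words $\lim_\omega\deg(f^j\circ\iota_n)/D_n=e^{o(j)}$ almost everywhere on this set. Lemma \ref{lemcritical} applies to $f^q$ and $W$. It gives $\mass_\omega(W)\le2^{-i/N}e^{o(i)}$ as $i\to\infty$, so $\mass_\omega(W)=0$.
\end{proof}

The next result will provide divisors of positive mass.

\begin{pro}\label{prounits}
Let $R$ be a wandering prime divisor defined over $K$. There is a factor $F_R$, for which $R$ is vertical, with the following property. For any $h\in F_R$ and any $i_0$, there are $i_1$ and $c$ such that
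$$\lim_\omega\frac{\deg(h\circ\iota_n)}{D_n}\le c\sum_{i=i_0}^{i_1}\mass_\omega(f^{-i}(R))\quad\text{for almost every }\omega.$$
\end{pro}

\begin{proof}
Let $U\subset K(X)^*$ be the group of functions whose divisor on $X$ is supported on $\bigcup_{i\ge0}f^{-i}(R)$. Consider the relations $u_0+\dots+u_s=0$ with $u_\alpha\in U$ and no vanishing proper subsum. Let $F_R$ be the algebraic closure in $K(X)$ of the field generated over $K$ by all the quotients $u_\alpha/u_\beta$. It is a factor, because $f^*$ preserves such relations.

The divisors $(f^i)^*R$ have no common components, and $\Cl(X)$ is finitely generated. So there are $N+1$ functions whose divisors are linearly independent combinations of them. An algebraic relation between these functions contains a minimal vanishing subsum. Hence some nontrivial monomial in them lies in $F_R$. So a component of some $f^{-i}(R)$ is vertical, and $R$ is vertical.

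The theorem of Brownawell and Masser \cite{BM} bounds the degrees of the quotients in a relation as above between $S$-units on a curve of genus $g$ by $c(s)(\#S+g)$. Apply it to the functions $u_\alpha\circ f^{i_0}\circ\iota_n$. Their zeros and poles lie above finitely many of the $f^{-i}(R)$ with $i\ge i_0$, or at the at most two points where $\iota_n$ is undefined. Finally $h$ is algebraic over finitely many of the functions $(u_\alpha/u_\beta)\circ f^{i_0}$, and we conclude by (D1).
\end{proof}

\subsection{Tangencies}
Let $Q$ be a prime divisor. Say that $\iota_n$ is \emph{tangent} to $Q$ at $t$ if $\iota_n(t)$ is a smooth point of $X$, and the pull-back of a local equation of $Q$ vanishes to order at least two at $t$. Put
$$\tang_\omega(Q):=\inf_{Q^\circ}\ \lim_\omega\frac{\#\{t\in\iota_n^{-1}(Q^\circ),\ \iota_n\text{ is tangent to }Q\text{ at }t\}}{D_n},$$
where $Q^\circ$ ranges over the dense open subsets of $Q$.

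\begin{pro}\label{protransverse}
For almost every $\omega$ there is a finite set $\mathcal B_\omega$ of prime divisors, depending measurably on $\omega$, with the following property. If $Q\notin\mathcal B_\omega$ is wandering and is not an iterated image of a ramified divisor, then $\tang_\omega(Q)=0$.
\end{pro}

\begin{proof}
The differential $df$ is an endomorphism of $\mathrm TX:=\Spec\operatorname{Sym}\Omega^1_X$. Let $Z_\omega$ be the smallest closed subset of $\mathrm TX$ containing the image of $d\iota_n$ for $\omega$-most $n$. It is irreducible and dominates $X$, and $df$ maps it dominantly to $Z_{\omega-1}$. We may restrict to a set of $\omega$ on which it is constant. Its normalization $Z$ is affine over $X$, hence divisorial. We measure degrees on $Z$ using the functions $z$ and $dz$.

There is a dense smooth open set $X_1\subset X$ over which the smooth locus of $Z$ maps smoothly. Let $\mathcal B_\omega$ consist of the prime divisors not meeting $X_1$.

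Let $Q$ be as in the statement. Choose an affine open set $U\subset X_1$ meeting $Q$, on which $Q$ is the divisor of a function $u$. On $Z|_U$ we have the regular functions $u$ and $\dot u:=du$, and the divisor of $u$ is reduced. So the polar divisor of $\dot u/u$ consists of those components of $\dv u$ on which $\dot u$ does not vanish identically. Let $T$ be the closure in $Z$ of the zero set of $\dot u$ on this polar divisor. It has codimension at least two.

Suppose that $\tang_\omega(Q)\ge\varepsilon>0$ on a subset of positive measure. Given $m$, choose $\omega$ in this subset and $j_1<\dots<j_m$ such that all $\omega-j_a$ lie in it. The maps $df^{j_a}$ induce dominant endomorphisms $\Phi_a$ of $Z$. By the hypotheses on $Q$, there is a dense open set $Q^\circ\subset Q\cap U$ such that the sets $f^{-j_a}(Q^\circ)$ are pairwise disjoint and $f^{j_a}$ is \'etale along $f^{-j_a}(Q^\circ)$. Let $\Sigma_a$ be the part of $\Phi_a^{-1}(T)$ lying over $f^{-j_a}(Q^\circ)$. Theorem \ref{thmineq} applies to these data. Let $\cE$ be its exceptional set.

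As $\tilde C_n$ has genus at most one, it carries a regular vector field $\partial$ with at most two zeros. For $\omega$-most $n$ we may scale $\partial$ so that $d\iota_n(\partial)$ lifts to a parametrized curve $\gamma_n$ in $Z$ not contained in $\cE$. Since $\deg\partial h\le2\deg h$ for each function $h$ on $\tilde C_n$, we have for $j=j_a$
$$\deg(\Phi_a\circ\gamma_n)\le3e_{n,j}D_{n-j}.$$

Let $t\in\iota_n^{-1}(f^{-j}(Q^\circ))$ be such that $\iota_{n-j}$ is tangent to $Q$ at $g_{n,j}(t)$, and $\partial$ does not vanish at $t$. Along $\Phi_a\circ\gamma_n$, the function $u$ vanishes to order at least two at $t$, and $\dot u=\partial u$. So $\dot u$ vanishes at $t$, while $\dot u/u$ has a pole there. As $Z$ is normal, this means that $\Phi_a(\gamma_n(t))\in T$. Hence
$$\#\gamma_n^{-1}(\Sigma_a)\ge(\varepsilon-o(1))\,e_{n,j}D_{n-j}.$$
Theorem \ref{thmineq} gives $m\varepsilon/3\le c\,m^{3/4}$, which is absurd for large $m$.
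\end{proof}

\section{Proof of the Main Theorem}\label{secproof}

We keep the minimal bad system of \S\ref{subsecminimal}. Fix a set $\Omega_1$ of positive measure on which the conclusions of Section \ref{sectower} hold, and on which $Y_\omega=Y$ and $\mathcal B_\omega=\mathcal B$ are constant.

\subsection{Choice of a ramified divisor}
We first choose a wandering ramified divisor $R$, and a function $h\in F_R$ with
\begin{equation}\label{eqpositive}
\lim_\omega\deg(h\circ\iota_n)/D_n>0
\end{equation}
on a subset of $\Omega_1$ of positive measure.

If $\nu=0$, take any $R$ given by Proposition \ref{prowandering}. If $\nu=1$, take $R$ horizontal for $\rho$. In both cases $F_R$ has dimension at least two, since $R$ is vertical for it. So $F_R=K(X)$ by minimality, and one of the coordinates $z$ satisfies \eqref{eqpositive}.

If $\nu=2$, Proposition \ref{prowandering} shows that both $\phi_1$ and $\phi_2$ have a wandering critical point. So they are maps of $\P^1$ of degrees $d_1,d_2\ge2$. For a height on $K$ with the Northcott property \cite{Mo}, the height of $\rho_i(x_l)$ grows like $d_i^l$. These two heights are comparable on $C$, so $d_1=d_2$. The ratio $\deg(\rho_1\circ\iota_n)/\deg(\rho_2\circ\iota_n)$ is then independent of $n$, and both $\rho_1$ and $\rho_2$ satisfy \eqref{eqpositive}.

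If a hypersurface $Y$ contains infinitely many products of two fibers of $\rho_i$, it is the preimage of a curve under $\rho_i\times\rho_i$. This cannot happen for both values of $i$, so we may assume that it does not happen for $i=1$. Take for $R$ the fiber of $\rho_1$ over a wandering critical point. By construction $F_R=K(\rho_1)$.

\subsection{Companion divisors}
Let $P$ be a component of $f^{-i}(R)$. Call a prime divisor $Q$ a \emph{companion} of $P$ if $f^M(Q)=f^M(P)$ for some $M$. Companions are wandering.

As $R$ is wandering, for any prime divisor $Q_0$ there is at most one $l\in\Z$ such that $f^{M+l}(Q_0)=f^M(R)$ for large $M$. So there is an $i_0$ such that, for $i\ge i_0$, every companion $Q$ of $P$ satisfies:
\begin{itemize}
\item[(a)] $Q\notin\mathcal B$, and $Q$ is not an iterated image of a ramified divisor;
\item[(b)] $Y\cap(P\times Q)$ has codimension at least two in $Y$.
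\end{itemize}
Indeed (b) is clear when $Y=X\times X$, and otherwise it says that $P\times Q\not\subset Y$. For $\nu=1$ this follows from Proposition \ref{propairs} (iii), since $P$ is horizontal. For $\nu=2$ it excludes only finitely many pairs.

By \eqref{eqpositive} and Proposition \ref{prounits}, we may fix $i\ge i_0$, a component $P$ of $f^{-i}(R)$, and $\varepsilon>0$ such that $\mass_\omega(P)\ge\varepsilon$ on a set $\Omega_2\subset\Omega_1$ of positive measure. By Propositions \ref{prothin} and \ref{protransverse}, we have on $\Omega_2$
\begin{equation}\label{eqfinal}
\mass_\omega(P^\circ)\ge\varepsilon\quad\text{and}\quad\tang_\omega(Q)=0
\end{equation}
for all dense open subsets $P^\circ\subset P$ and all companions $Q$.

Let $\mathcal P$ be the set of companions $Q$ such that $f^l(Q)$ is ramified for some $l\ge0$. It is finite, because the ramified divisor $f^l(Q)$ determines $l$. By (b), the closed set
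$$T:=\bigcup_{Q\in\mathcal P}Y\cap(P\times Q)$$
has codimension at least two in the divisorial variety $Y$.

\subsection{The contradiction}
We measure degrees on $Y$ using the coordinates $z$ of both factors. Given $m$, choose $\omega\in\Omega_2$ and $j_1<\dots<j_m$ with all $\omega-j_a\in\Omega_2$. The maps $\Phi_a:=(f\times f)^{j_a}$ are finite endomorphisms of $Y$. Let $\cE\subset Y$ be the exceptional set that Theorem \ref{thmineq} attaches to them and to $T$.

By Proposition \ref{propairs} there are an integer $M$ and, for $\omega$-most $n$, a pair curve $\gamma_n:\Gamma_n\dashrightarrow Y$ of depth $M$ not contained in $\cE$. We may increase $M$, so we assume $M>j_m+i$.

Fix $j=j_a$ and put $\psi:=f^{M-j}$. This map is ramified along $P$. It is unramified along every companion outside $\mathcal P$. By \eqref{eqfinal} we can choose a dense open set $P^\circ\subset P$, the same for all $a$, such that:
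\begin{itemize}
\item the sets $f^{-j_a}(P^\circ)$ are pairwise disjoint;
\item $\psi(P^\circ)$ and $\psi^{-1}(\psi(P^\circ))$ lie in the smooth locus of $X$, and each point of the latter lies on exactly one component of $\psi^{-1}(\psi(P))$;
\item for $\omega$-most $n$, the curve $\iota_{n-j}$ has at most $\varepsilon D_{n-j}/2$ points of tangency with these components in $\psi^{-1}(\psi(P^\circ))$.
\end{itemize}
The sets $\Sigma_a:=\Phi_a^{-1}(T\cap(P^\circ\times X))$ are then pairwise disjoint.

Let $p,p':\Gamma_n\to\tilde C_{n-j}$ be the two natural maps. They become equal after composition with $g_{n-j,M-j}$, so they have the same degree $d$. Thus $\deg(\Phi_a\circ\gamma_n)=2dD_{n-j}$. Both $d$ and the number of branch points of $p$ are bounded independently of $n$. By \eqref{eqfinal}, at least $(\varepsilon-o(1))dD_{n-j}$ points $t\in\Gamma_n$ satisfy $\iota_{n-j}(p(t))\in P^\circ$.

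For all but boundedly many such $t$, the map $g_{n-j,M-j}$ is unramified at $p(t)$ and $p'(t)$. Then $\psi\circ\iota_{n-j}$ has the same order of contact with $\psi(P)$ at these two points. This order is at least two, because $\psi$ is ramified along $P$. Let $Q$ be the component of $\psi^{-1}(\psi(P))$ through $\iota_{n-j}(p'(t))$. If $Q\notin\mathcal P$, then $\iota_{n-j}$ must be tangent to $Q$ at $p'(t)$. This happens for at most $\varepsilon dD_{n-j}/2$ values of $t$. For the remaining ones we have $Q\in\mathcal P$, that is $\gamma_n(t)\in\Sigma_a$. Therefore
$$\lim_\omega\frac{\#\gamma_n^{-1}(\Sigma_a)}{\deg(\Phi_a\circ\gamma_n)}\ge\frac\varepsilon4\quad\text{for }a=1,\dots,m.$$
Theorem \ref{thmineq} gives $m\varepsilon/4\le c\,m^{3/4}$ with $c$ independent of $m$. This is absurd for large $m$. So there is no bad system, and the Main Theorem is proved. \qed

\begin{thebibliography}{99}

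\bibitem{Ba} B.~Barrios, \emph{An upper bound for the generalized greatest common divisor of rational points}, arXiv:2411.06050.

\bibitem{BGT} J.~Bell, D.~Ghioca and T.~Tucker, \emph{The dynamical Mordell--Lang problem for \'etale maps}, Amer. J. Math. 132 (2010).

\bibitem{BGKT} R.~Benedetto, D.~Ghioca, P.~Kurlberg and T.~Tucker, \emph{A case of the dynamical Mordell--Lang conjecture}, Math. Ann. 352 (2012).

\bibitem{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).

\bibitem{BM} W.~D.~Brownawell and D.~Masser, \emph{Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. 100 (1986).

\bibitem{CZ} P.~Corvaja and U.~Zannier, \emph{Some cases of Vojta's conjecture on integral points over function fields}, J. Algebraic Geom. 17 (2008).

\bibitem{FW} G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, Vieweg, 1984.

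\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{GT} D.~Ghioca and T.~Tucker, \emph{Periodic points, linearizing maps, and the dynamical Mordell--Lang problem}, J. Number Theory 129 (2009).

\bibitem{Gi} W.~Gignac, \emph{Measures and dynamics on Noetherian spaces}, J. Geom. Anal. 24 (2014).

\bibitem{La} S.~Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

\bibitem{LM} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{Ma} Y.~Matsuzawa, \emph{Growth of generalized greatest common divisors along orbits of self-rational maps on projective varieties}, arXiv:2507.05027.

\bibitem{Mo} A.~Moriwaki, \emph{Arithmetic height functions over finitely generated fields}, Invent. Math. 140 (2000).

\bibitem{Po} B.~Poonen, \emph{$p$-adic interpolation of iterates}, Bull. Lond. Math. Soc. 46 (2014).

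\bibitem{Re} D.~Rees, \emph{Izumi's theorem}, in Commutative algebra, MSRI Publ. 15, Springer, 1989.

\bibitem{X1} J.~Xie, \emph{Intersection of valuation rings in $k[x,y]$}, arXiv:1403.6052.

\bibitem{X2} J.~Xie, \emph{The dynamical Mordell--Lang conjecture for polynomial endomorphisms of the affine plane}, Ast\'erisque 394 (2017).

\bibitem{X3} J.~Xie, \emph{Around the dynamical Mordell--Lang conjecture}, arXiv:2307.05885.

\bibitem{X4} J.~Xie, \emph{The existence of Zariski dense orbits for endomorphisms of projective surfaces}, J. Amer. Math. Soc. 38 (2025).

\bibitem{XYZ} J.~Xie, S.~Yang and A.~Zheng, \emph{Dynamical Mordell--Lang conjecture for split self-maps of affine curve times projective curve}, arXiv:2602.08608.

\bibitem{Ya} K.~Yamanoi, \emph{Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. 16 (2004).

\bibitem{YZ1} S.~Yang and A.~Zheng, \emph{Local height arguments toward the dynamical Mordell--Lang conjecture}, arXiv:2605.11676.

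\bibitem{YZ2} S.~Yang and A.~Zheng, \emph{On the DML(1) property for regular endomorphisms of affine spaces: the $\mathbb G_m$-case}, arXiv:2609.29107.

\bibitem{YZ3} S.~Yang and A.~Zheng, \emph{On the DML(1) property for regular endomorphisms of affine spaces: multiplicities of points at infinity}, arXiv:2610.05850.

\bibitem{Zh} Y.~Zhang, \emph{On dynamical Mordell--Lang conjecture for split map}, arXiv:2609.07419.

\end{thebibliography}

\end{document}
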